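\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setenumerate{label={\rm(\alph*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Haus}{\mathscr{H}^{n-1}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Steady power-law fluids for every $p>1$]{Steady power-law fluids in three dimensions\\ for every exponent $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lipschitz truncation yields steady flows of power-law fluids for $p>\frac{2n}{n+2}$, where the convective term is compact. We prove existence for arbitrarily large forces whenever $p>\frac{2(n-1)}{n+1}$, hence for all $p>1$ in three dimensions. No defect measure appears, and the constitutive law holds almost everywhere. The solutions are weak solutions in the usual sense if $p\geq\frac{2n}{n+2}$ or if the system has a zero order term. Otherwise the kinetic energy may be infinite, and the convective term is an iterated Lebesgue integral. The proof rests on a Lusin-type construction of solenoidal Lipschitz test fields.
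\end{abstract}

\maketitle

\section{Introduction}

The existence theory for fluids with shear dependent viscosity goes back to \textsc{Ladyzhenskaya} \cite{Lad} and \textsc{Lions} \cite{Lio}. In the steady case one seeks, on a bounded domain $\Omega\subset\R^n$, a velocity $u$ and a pressure $\pi$ with
\begin{align}\label{eq:system}
\alpha(u-v)+\di(u\otimes u)-\di S(\E u)+\nabla\pi=-\di F,\quad \di u=0,\quad u|_{\partial\Omega}=0.
\end{align}
Here $\E u$ is the symmetric gradient, and $F$, $v$ and $\alpha\geq0$ are given. Steady flows correspond to $\alpha=0$, while $\alpha>0$ describes linear friction or an implicit time step. The stress $S\colon\R^{n\times n}_{\rm sym}\to\R^{n\times n}_{\rm sym}$ is continuous and satisfies
\begin{align}\label{eq:S}
\begin{gathered}
(S(A)-S(A')):(A-A')\geq0,\\
S(A):A\geq c_0^{-1}|A|^p-c_0,\qquad |S(A)|\leq c_0(1+|A|^{p-1}),
\end{gathered}
\end{align}
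the model being $S(A)=|A|^{p-2}A$. A \emph{weak solution} is a map $u\in W^{1,p}_{0,\di}(\Omega)\cap L^2(\Omega)$ such that
\begin{align}\label{eq:weak}
\int_\Omega\big(S(\E u)-u\otimes u\big):\nabla\varphi+\alpha(u-v)\cdot\varphi\dif x=\int_\Omega F:\nabla\varphi\dif x
\end{align}
for all solenoidal $\varphi\in C^\infty_c(\Omega)$.

Monotone operators produce weak solutions for $p\geq\frac{3n}{n+2}$. By truncating in $L^\infty$, \textsc{Frehse, M\'alek \& Steinhauer} \cite{FMS97} and \textsc{R\r{u}\v{z}i\v{c}ka} \cite{Ruz} reached $p>\frac{2n}{n+1}$. The Lipschitz truncation of \textsc{Acerbi \& Fusco} \cite{AF} then led to
\begin{align}\label{eq:old}
p>\frac{2n}{n+2},
\end{align}
see \cite{FMS03,DMS}. In the plane this covers every $p>1$, and even the nearly linear Prandtl--Eyring law can be treated \cite{BDF}. In three dimensions it means $p>\frac65$.

By the work of \textsc{Breit, Diening \& Gmeineder} \cite{BDG}, the truncation itself is available down to functions of bounded variation. The restriction \eqref{eq:old} comes from the convective term. At $p=\frac{2n}{n+2}$ the embedding $W^{1,p}_0\hookrightarrow L^2$ is not compact, and below this value $u\otimes u$ need not be integrable. To our knowledge, \eqref{eq:old} is the best range known for steady flows with large data. For unsteady flows the same bound appears in \cite{DRW}. Below it there are dissipative solutions, which contain a Reynolds stress as an extra unknown \cite{AbFe}, and solutions built by convex integration \cite{BMS}.

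The aim of this paper is to replace \eqref{eq:old} by
\begin{align}\label{eq:new}
p>p_0:=\frac{2(n-1)}{n+1}.
\end{align}
For $n=3$ this is the full range $p>1$. Condition \eqref{eq:new} is \eqref{eq:old} in dimension $n-1$, so it makes $u\otimes u$ integrable over almost every hyperplane $\Sigma_{\xi,t}:=\{x\cdot\xi=t\}$. This suggests how to read the convective term when the kinetic energy is infinite.

\begin{definition}\label{def:slice}
A Borel map $T\colon\Omega\to\R^{n\times n}$ is \emph{slicewise integrable} if there is a matrix-valued distribution $[T]$ such that, for all unit vectors $\xi$ and all $\chi\in C_c^\infty(\Omega)$,
\begin{align*}
\langle[T],\chi\rangle\,\xi=\int_\R\Big(\int_{\Sigma_{\xi,t}}\chi\,T\xi\dif\Haus\Big)\dif t.
\end{align*}
The inner integral is required to converge absolutely for a.e.\ $t$ and to be an integrable function of $t$.
\end{definition}

The distribution $[T]$ is determined by $T$, and $[T]=T$ for $T\in L^1_{\rm loc}(\Omega)$ by Fubini's theorem. Testing $\di[T]$ with $\varphi$ means integrating $Te_j\cdot\partial_j\varphi$ first over $\{x_j=t\}$ and then over $t$.

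The core of the proof is an a priori estimate. Suppose that $u\in L^2\cap W^{1,p}$ solves $\di(u\otimes u)+\nabla\pi=\di H$ near the closed unit ball $\overline B$, where $p_0<p<2$. Let $\frac2p-1<\gamma<1$. We show that
\begin{align}\label{eq:heart}
\Big|\int_B u\otimes u:M\dif x\Big|\leq c\,\|M\|_{C^\gamma}\big(\|u\|_{W^{1,p}(B)}^2+\|H\|_{L^1(B)}\big)
\end{align}
for all \emph{trace-free} $M$ vanishing outside $B$. Thus the equation controls the part of $u\otimes u$ which cannot be absorbed into the pressure, although it does not control $|u|^2$. To prove \eqref{eq:heart} we construct a solenoidal Lipschitz field whose gradient is small in $L^1$ and nearly equal to $M$ where $|u|^2$ concentrates. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $\Omega\subset\R^n$ be a bounded domain, and let $S$ satisfy \eqref{eq:S} with $p_0<p<2$. For all $F\in L^{p'}(\Omega)$, $v\in L^2(\Omega)$ and $\alpha\geq0$ there are $u\in W^{1,p}_{0,\di}(\Omega)$ and a Borel function $\pi\colon\Omega\to\R$ with the following properties:
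\begin{enumerate}
\item\label{it:eq} \emph{(Momentum equation)} The tensor $u\otimes u+\pi I$ is slicewise integrable, and
\[
\alpha(u-v)+\di[u\otimes u+\pi I]-\di S(\E u)=-\di F\qquad\text{in }\mathscr D'(\Omega).
\]
\item\label{it:cv} \emph{(Control volumes)} Let $h\geq0$ be Lipschitz with compact support in $\Omega$, and put $\nu:=-\nabla h/|\nabla h|$. For a.e.\ $t>0$,
\[
\int_{\{h=t\}}\big(u\otimes u+\pi I-S(\E u)+F\big)\nu\dif\Haus+\alpha\int_{\{h>t\}}(u-v)\dif x=0,
\]
and both integrals converge absolutely.
\item\label{it:en} \emph{(Energy inequality)} With the second term omitted if $\alpha=0$,
\[
\int_\Omega S(\E u):\E u\dif x+\alpha\int_\Omega(u-v)\cdot u\dif x\leq\int_\Omega F:\nabla u\dif x.
\]
\item\label{it:weak} \emph{(Weak solutions)} Identity \eqref{eq:weak} holds for every solenoidal $\varphi\in C_c^\infty(\Omega)$ with $u\in L^2(\supp\varphi)$. If $\alpha>0$ or $p\geq\frac{2n}{n+2}$, then $u\in L^2(\Omega)$ and $u$ is a weak solution.
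\end{enumerate}
\end{theorem}

In three dimensions, \ref{it:weak} gives ordinary weak solutions at the endpoint $p=\frac65$, and for all $p>1$ when $\alpha>0$. For $\alpha=0$ and $p<\frac65$ we do not claim that $u\in L^2$. In that range limits of smooth solutions can have infinite kinetic energy (Remark~\ref{rem:failure}), so a notion of solution which is stable under limits has to go beyond \eqref{eq:weak}. Property~\ref{it:cv} is the balance of momentum in its original integral form.

Our compactness result fails at $p=p_0$. For $1<p<p_0$, which requires $n\geq4$, steady weak solutions exist again, but they are dense in the energy space. Both facts are shown in Subsection~\ref{sec:sharp}. We leave open the existence at $p=p_0$, and we make no claim on unsteady flows.

Several earlier ideas enter. \textsc{DiPerna \& Majda} \cite{DM} found that concentrations on thin sets can cancel in the planar Euler equations with bounded kinetic energy, by adapting test fields to one-dimensional projections of these sets; see also \textsc{Zheng} \cite{Zhe}. That a differential constraint regularises projections of a measure is the principle behind \textsc{Allard}'s constancy lemma \cite{All} and behind \cite{ADHR}. Our correction is related to \textsc{Alberti}'s Lusin theorem for gradients \cite{Alb}. As in \cite{BDG}, it acts on a small fraction of the local scale, which makes the error small.

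Section~\ref{sec:prelim} contains the tools on slices, singular integrals and maximal operators. In Section~\ref{sec:main} we construct the correction, derive \eqref{eq:heart} and pass to the limit in the convective term. Theorem~\ref{thm:main} is proved in Subsection~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq3$, $\Omega\subset\R^n$ is bounded, open and connected, and $B:=B_1(0)$. We write $|A|$ for the Lebesgue measure of a set, $(\nabla\varphi)_{ij}:=\partial_j\varphi_i$ and $(\di T)_i:=\sum_j\partial_jT_{ij}$. For a kernel $\phi$ on $\R^d$ we put $\phi_r:=r^{-d}\phi(\cdot/r)$. The space $W^{1,p}_{0,\di}(\Omega)$ is the closure of the set $C^\infty_{c,\di}(\Omega)$ of solenoidal test fields. Functions on $\Omega$ are extended by zero, and we use Borel representatives. Except in Subsection~\ref{sec:sharp} we fix
\[
p_0<p<2,\qquad \beta:=\frac2p-1<\gamma<1,\qquad 1<s<2.
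\]
The $\gamma$-H\"older seminorm on $\R^n$ is denoted by $|\cdot|_\gamma$.

\subsection{Slices}

The matrices $a\otimes\xi$ with $a\perp\xi$ span the trace-free matrices. Fix unit vectors $a_l\perp\xi_l$, $1\leq l\leq n^2-1$, such that the $a_l\otimes\xi_l$ form a basis. For a Borel map $g$ on $B$ let
\[
\|g\|_{\rm sl}:=\max_l\bigg(\int_\R\Big(\int_{B\cap\Sigma_{\xi_l,t}}|g|\dif\Haus\Big)^{\frac p2}\dif t\bigg)^{\frac2p}.
\]

\begin{lemma}\label{lem:slice}
The following hold:
\begin{enumerate}
\item\label{it:prod} $\|f_1f_2\|_{\rm sl}\leq c\,\|f_1\|_{W^{1,p}(B)}\|f_2\|_{W^{1,p}(B)}$.
\item\label{it:fub} Let $T=W+\pi I$ be slicewise integrable, let $M\in C_c^\infty(\Omega)$ be trace-free, and let $W\in L^1(\supp M)$. Then $\langle[T],M\rangle=\int W:M\dif x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Ad \ref{it:prod}. Extend $f_i$ to $W_0^{1,p}(2B)$. Since $\frac{p(n-1)}{n-1-p}>2$, Sobolev's inequality gives $\|f_i\|_{L^2(\Sigma_{\xi_l,t})}\leq c\|\nabla f_i\|_{L^p(\Sigma_{\xi_l,t})}$ for a.e.\ $t$. Now apply the Cauchy--Schwarz inequality on the slice and then in $t$.

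Ad \ref{it:fub}. Write $M=\sum_lm_l\,a_l\otimes\xi_l$. As $a_l\cdot T\xi_l=a_l\cdot W\xi_l$, the claim follows from Definition~\ref{def:slice} and Fubini's theorem.
\end{proof}

\subsection{Singular integrals and the Lipschitz truncation}

Let $\Gamma$ be the fundamental solution of $\Delta$. For matrix fields $H$ define
\[
\mathcal QH:=\Delta^{-1}\di\di H,\qquad \mathcal YH:=\nabla\Delta^{-1}\di\big(H-(\mathcal QH)I\big).
\]
Both operators are built from Riesz transforms, so they are bounded on $L^q(\R^n)$ for $1<q<\infty$. They satisfy
\begin{align}\label{eq:helm}
\di H=\di\mathcal YH+\nabla\mathcal QH.
\end{align}
We use the Lipschitz truncation through the following consequence of it.

\begin{lemma}[{\cite[Lemma~1.2]{FMP}}]\label{lem:FMP}
Let $D$ be a ball and let $(w_k)$ be bounded in $W^{1,p}(D;\R^n)$. Along a subsequence there are $z_k\in W^{1,p}(D;\R^n)$ such that $(|\nabla z_k|^p)$ is equi-integrable and $|\{z_k\neq w_k\text{ or }\nabla z_k\neq\nabla w_k\}|\to0$.
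\end{lemma}

If $w_k\rightharpoonup0$, then $z_k\to0$ in measure. By the theorems of Poincar\'e and Rellich, $z_k\to0$ weakly in $W^{1,p}(D)$ and strongly in $L^p(D)$.

\subsection{Maximal operators}

By \eqref{eq:new} we can fix $\sigma\in(0,1)$ so small that $\vartheta:=\frac{p(1-\sigma)}{n-1}\in(0,1)$ satisfies $2(1-\vartheta)<p$. For $u\in W^{1,p}(\R^n)$ and $H\in L^s(\R^n)$ put $\mu:=(|u|^p+|\nabla u|^p)\dif x$ and
\begin{align}\label{eq:Lambda}
\mathcal Nu(x):=\sup_{0<r\leq1}r^{1-\sigma}\Big(\frac{\mu(B_r(x))}{r^n}\Big)^{\frac1p},\qquad
\Lambda:=(\mathcal Nu)^2+(\mathcal M|H|^s)^{\frac1s},
\end{align}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The \emph{bad set} is the open set
\[
\mathcal O_\lambda:=\{x\colon\mu(B_r(x))>\lambda r\text{ for some }r\in(0,1]\}.
\]

\begin{lemma}\label{lem:max}
There is $b=b(n,p,\sigma,s)>1$ such that the following holds, uniformly for $(u,H)$ in bounded subsets of $W^{1,p}\times L^s$:
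\begin{enumerate}
\item\label{it:m1} $\mathcal O_\lambda$ is covered by balls whose radii sum to at most $c/\lambda$.
\item\label{it:m2} $\int_{\Omega\setminus\mathcal O_\lambda}\Lambda^b\dif x\leq c(\lambda)$.
\item\label{it:m3} $|\Omega\cap\{\Lambda>L\}|\to0$ as $L\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item \ref{it:m1} follows from Vitali's covering lemma. For $x\notin\mathcal O_\lambda$ and $r\leq1$,
\[
r^{p(1-\sigma)-n}\mu(B_r(x))=\Big(\frac{\mu(B_r(x))}{r}\Big)^{\vartheta}\Big(\frac{\mu(B_r(x))}{r^n}\Big)^{1-\vartheta}\leq c\lambda^\vartheta\mathcal M\mu(x)^{1-\vartheta}.
\]
Choose $b\in(1,s)$ with $2b(1-\vartheta)<p$. By the weak type estimate, powers less than one of $\mathcal M\mu$ and $\mathcal M|H|^s$ have bounded integrals over $\Omega$. This gives \ref{it:m2}. Item \ref{it:m3} follows from \ref{it:m2} and $|\mathcal O_\lambda|\leq c\lambda^{-n}$.
\end{proof}

\section{The convective term beyond the Sobolev embedding}\label{sec:main}

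We first show that the usual route, through a bound for $u$ in $L^2$, is closed.

\begin{remark}[Failure of the kinetic energy bound]\label{rem:failure}
Let $n=3$, $1<p<\frac65$, $\alpha=0$ and $S(A)=|A|^{p-2}A$. By \textsc{Gavrilov} \cite{Gav} there is $0\neq U\in C^\infty_{c,\di}(B)$ such that $\di(U\otimes U)$ is a gradient. Take disjoint balls $B_{r_j}(x_j)$ with $r_j\leq2^{-j}$ in a compact subset of $\Omega$, and let
\[
u_k(x):=\sum_{j\leq k}r_j^{-3/2}\,U\Big(\frac{x-x_j}{r_j}\Big).
\]
Then $u_k$ is a smooth weak solution for $F_k:=S(\E u_k)$. Since $\sum_jr_j^{3-5p/2}<\infty$, the $u_k$ converge strongly in $W^{1,p}$ and the $F_k$ in $L^{p'}$. All summands have the same $L^2$-norm, so the limit is not in $L^2_{\rm loc}(\Omega)$.
\end{remark}

\subsection{A solenoidal Lipschitz correction}

We begin with one shear direction and one scale.

\begin{lemma}\label{lem:shear}
Let $g\geq0$ with $\|g\|_{\rm sl}\leq1$, let $\delta,r\in(0,1]$, and let $(a,\xi)=(a_l,\xi_l)$ for some $l$. Suppose that $m\in C_c^\infty(B)$ satisfies $|\nabla^im|\leq r^{-i}$ for $0\leq i\leq3$. Then
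\[
m\,a\otimes\xi=\nabla\psi+R+N,
\]
where $\psi,R,N$ vanish outside $B$, $\psi$ is Lipschitz and solenoidal, $N$ is Lipschitz and trace-free, and
\begin{gather*}
\|\nabla\psi\|_\infty\leq c,\qquad\|\nabla\psi\|_1\leq c\delta,\qquad\int_Bg|R|\dif x\leq(\delta r)^{-\beta},\\
\|N\|_\infty\leq c\delta,\qquad\|\nabla N\|_\infty\leq\frac cr.
\end{gather*}
\end{lemma}
\begin{proof}
Let $\rho(t):=\int_{B\cap\Sigma_{\xi,t}}g\dif\Haus$, and let $Z:=\{\rho>(\delta r)^{-2/p}\}\subset\R$ be the set of bad slices. From $\int\rho^{p/2}\dif t\leq1$ we get
\begin{align}\label{eq:Z}
|Z|\leq\delta r,\qquad\int_{\R\setminus Z}\rho\dif t\leq(\delta r)^{-\frac2p(1-\frac p2)}=(\delta r)^{-\beta}.
\end{align}
Take an even $\eta\in C_c^\infty(-1,1)$ with integral one. Then $K:=\frac12(|\cdot|-\eta*|\cdot|)$ is Lipschitz with compact support, and $K''+\eta$ is the Dirac mass at $0$. Hence $w:=(rK(\cdot/r))*\one_Z$ satisfies
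\begin{align}\label{eq:w}
w''=\one_Z-\eta_r*\one_Z,\qquad\frac{|w|}{r^2}+\frac{|w'|}r+|\eta_r*\one_Z|+r|(\eta_r*\one_Z)'|\leq c\delta.
\end{align}
We evaluate these functions at $x\cdot\xi$ and define the solenoidal field
\[
\psi:=a\,\partial_\xi(mw)-\xi\,\partial_a(mw)=mw'a+wd,\qquad d:=a\,\partial_\xi m-\xi\,\partial_am.
\]
The second equality uses $a\perp\xi$. Then $\nabla\psi=m\one_Z\,a\otimes\xi-N$ with
\[
N:=m\,(\eta_r*\one_Z)\,a\otimes\xi-w'(a\otimes\nabla m+d\otimes\xi)-w\nabla d.
\]
The field $N$ is trace-free because $\nabla\psi$ and $a\otimes\xi$ are. Its bounds follow from \eqref{eq:w}. Together with $|Z|\leq\delta$ they imply the bounds for $\nabla\psi$. Finally, $R:=m\one_{\R\setminus Z}\,a\otimes\xi$ is estimated by \eqref{eq:Z}.
\end{proof}

The error $N$ is small in $C^\gamma$, since $\gamma<1$. The cost $r^{-\beta}$ can be summed over the scales of a $C^\gamma$-function, since $\gamma>\beta$. This allows us to iterate.

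\begin{proposition}[Lipschitz correction]\label{prop:corr}
There are $\delta_0\in(0,1)$ and $c>0$, depending only on $n,p,\gamma$, with the following property. Let $0<\delta\leq\delta_0$, let $g\geq0$ with $\|g\|_{\rm sl}<\infty$, and let $M$ be trace-free with $|M|_\gamma\leq1$ and $M=0$ outside $B$. Then there is a solenoidal Lipschitz field $\varphi$, vanishing outside $B$, such that
\[
\|\nabla\varphi\|_\infty\leq c,\qquad\|\nabla\varphi\|_1\leq c\delta,\qquad\int_Bg\,|M-\nabla\varphi|\dif x\leq c\,\delta^{-\beta}\|g\|_{\rm sl}.
\]
\end{proposition}
\begin{proof}
We may assume $\|g\|_{\rm sl}=1$. With a mollifier $\phi\in C_c^\infty(B)$ put
\[
M^{(j)}(x):=(\phi_{2^{-j}}*M)\big((1+2^{1-j})x\big),\qquad j\geq0.
\]
These fields are trace-free and lie in $C_c^\infty(B)$. They satisfy $|M^{(j)}-M|\leq c2^{-j\gamma}$ and $|\nabla^iM^{(j)}|\leq c2^{j(i-\gamma)}$ for $1\leq i\leq3$. Telescoping yields
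\[
M=\sum_{j\geq0}\sum_lm_{j,l}\,a_l\otimes\xi_l,\qquad m_{j,l}\in C_c^\infty(B),\quad|\nabla^im_{j,l}|\leq c2^{j(i-\gamma)}\quad(0\leq i\leq3).
\]
Apply Lemma~\ref{lem:shear} with $r=2^{-j}$ to $c^{-1}2^{j\gamma}m_{j,l}$ and sum up. We obtain $M=\nabla\varphi_1+R_1+M_1$, where all terms vanish outside $B$, $\varphi_1$ is solenoidal, $M_1$ is trace-free, and
\begin{align}\label{eq:step}
\|\nabla\varphi_1\|_\infty\leq c,\quad\|\nabla\varphi_1\|_1\leq c\delta,\quad\int_Bg|R_1|\dif x\leq c\sum_{j\geq0}2^{-j\gamma}(\delta2^{-j})^{-\beta}\leq c\delta^{-\beta}.
\end{align}
Moreover, splitting the following sum at $2^j=\delta/|x-y|$,
\[
|M_1(x)-M_1(y)|\leq c\sum_{j\geq0}2^{-j\gamma}\min\{\delta,2^j|x-y|\}\leq c\,\delta^{1-\gamma}|x-y|^\gamma.
\]
Choose $\delta_0$ so small that this gives $|M_1|_\gamma\leq\frac12$. Repeating the construction, we find $M_{i-1}=\nabla\varphi_i+R_i+M_i$ with $|M_i|_\gamma\leq2^{-i}$, where $\varphi_i$ and $R_i$ obey \eqref{eq:step} with an extra factor $2^{1-i}$. Then $\varphi:=\sum_i\varphi_i$ satisfies $M-\nabla\varphi=\sum_iR_i$ and has the required properties.
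\end{proof}

\subsection{Estimates for the convective stress}

Let $u\in W^{1,p}_0(\Omega)\cap L^2(\Omega)$ and $H\in L^s(\Omega)$ satisfy
\begin{align}\label{eq:euler}
\int_\Omega(u\otimes u-H):\nabla\varphi\dif x=0\qquad\text{for all }\varphi\in C^\infty_{c,\di}(\Omega).
\end{align}
By mollification, \eqref{eq:euler} extends to solenoidal Lipschitz fields with compact support in $\Omega$. We write $G:=u\otimes u-\frac1n|u|^2I$ and define $\Lambda$ by \eqref{eq:Lambda}.

\begin{lemma}\label{lem:G}
Let $\varepsilon:=\frac{\sigma}{2s'}$. Then the following hold:
\begin{enumerate}
\item\label{it:G1} If $K\subset\Omega$ is compact and $\supp\zeta\subset K$, then
\[
\Big|\int G\zeta\dif x\Big|\leq c_K|\zeta|_\gamma\big(\|u\|_{W^{1,p}}^2+\|H\|_1\big).
\]
\item\label{it:G2} If $\omega\in C_c^\infty(B)$ has mean zero, $r\leq1$ and $B_r(x)\Subset\Omega$, then
\[
|\omega_r*G(x)|\leq c_\omega\,r^\varepsilon\Lambda(x).
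\]
\end{enumerate}
\end{lemma}
\begin{proof}
Identity \eqref{eq:euler} is invariant under translations and dilations of $x$, so let first $B\Subset\Omega$. Let $W$ differ from $u\otimes u$ by a constant matrix. For $M$ as in Proposition~\ref{prop:corr}, take the field $\varphi$ belonging to $g:=|W|$. Since $\int W:\nabla\varphi\dif x=\int H:\nabla\varphi\dif x$,
\begin{align}\label{eq:basic}
\Big|\int_BW:M\dif x\Big|\leq c\,\delta^{-\beta}\|W\|_{\rm sl}+\int_B|H||\nabla\varphi|\dif x.
\end{align}

Ad \ref{it:G1}. For $W=u\otimes u$ and $\delta=\delta_0$, Lemma~\ref{lem:slice}\ref{it:prod} turns \eqref{eq:basic} into \eqref{eq:heart}. Take $M=\zeta A$ with constant trace-free matrices $A$, rescale, and use a partition of unity.

Ad \ref{it:G2}. Let $\bar u$ be the mean of $u$ over $B_r(x)$ and $e:=r(\fint_{B_r(x)}|\nabla u|^p)^{1/p}$. Then $e\leq cr^\sigma\mathcal Nu(x)$. Comparing means over balls with radii $r,2r,4r,\dots,1$ by Poincar\'e's inequality, we also get $|\bar u|\leq c\,\mathcal Nu(x)$. The field $W:=u\otimes u-\bar u\otimes\bar u$ satisfies $|W|\leq|u-\bar u|(|u|+|\bar u|)$. We rescale $B_r(x)$ to $B$ and use \eqref{eq:basic}, Lemma~\ref{lem:slice}\ref{it:prod} and $\|\nabla\varphi\|_{s'}\leq c\delta^{1/s'}$. As $\omega$ annihilates constants,
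\begin{align*}
|\omega_r*G(x)|&\leq c\,\delta^{-\beta}e\,(e+|\bar u|)+c\,\delta^{\frac1{s'}}\Big(\fint_{B_r(x)}|H|^s\dif y\Big)^{\frac1s}\\
&\leq c\,\big(\delta^{-1}r^\sigma+\delta^{\frac1{s'}}\big)\Lambda(x).
\end{align*}
The choice $\delta:=\delta_0r^{\sigma/2}$ gives the claim.
\end{proof}

\subsection{Passage to the limit}\label{sec:limit}

In this subsection we assume that
\begin{align}\label{eq:seq}
u_k\rightharpoonup u\ \text{ in }W^{1,p}_0(\Omega),\qquad H_k\rightharpoonup H\ \text{ in }L^s(\Omega),\qquad(u_k,H_k)\text{ satisfies \eqref{eq:euler}},
\end{align}
and that each $u_k$ is bounded. No uniform bound in $L^2$ is assumed. Let $G_k$, $\Lambda_k$ and $\mathcal O_{\lambda,k}$ be the objects associated with $(u_k,H_k)$. We pass to subsequences without relabelling. By Rellich's theorem and Lemma~\ref{lem:G}\ref{it:G1}, we may assume that $u_k\to u$ a.e.\ and that $(G_k)$ converges in $\mathscr D'(\Omega)$.

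The next lemma says that singular integrals of $G_k$ converge in measure.

\begin{lemma}\label{lem:measure}
Let $L$ be a homogeneous differential operator of order four with constant coefficients. Suppose that $X_k\in L^1_{\rm loc}(\Omega)$ converge in $\mathscr D'(\Omega)$ and satisfy $\Delta^2X_k=LG_k$ in $\Omega$. Then, on each compact $K\subset\Omega$, the sequence $(X_k)$ is Cauchy in measure and $|X_k|\leq c_K(1+\Lambda_k)$ a.e.
\end{lemma}
\begin{proof}
Choose a radial $\kappa\in C_c^\infty(B)$ with $\int\kappa\dif x=1$ and $\int|x|^2\kappa\dif x=0$. By Newton's theorem $f:=\Gamma*(\kappa_{1/2}-\kappa)$ lies in $C_c^\infty(B)$. It is radial, and $2n\int f\dif x=\int|x|^2\Delta f\dif x=0$. So $\omega:=\Gamma*f\in C_c^\infty(B)$ as well, and $\kappa_{1/2}-\kappa=\Delta^2\omega$.

For $x\in K$ and small $r$ it follows that $(\kappa_{r/2}-\kappa_r)*X_k(x)$ is a fixed linear expression in the matrices $(\partial^\iota\omega)_r*G_k(x)$ with $|\iota|=4$. We apply Lemma~\ref{lem:G}\ref{it:G2} at the scales $2^{-j}r$ and sum over $j\geq0$. At Lebesgue points of $X_k$ in $K$ this yields
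\[
|X_k-\kappa_r*X_k|\leq c\,r^\varepsilon\Lambda_k.
\]
For fixed $r$ the functions $\kappa_r*X_k$ converge uniformly on $K$. Together with Lemma~\ref{lem:max}\ref{it:m3} this proves both claims.
\end{proof}

We now introduce the pressure. Put $V_k:=H_k-(\mathcal QH_k)I$ and $V:=H-(\mathcal QH)I$. Then $V_k\rightharpoonup V$ in $L^s$ and $\di\di V_k=0$. By de Rham's theorem there are $P_k\in L^s_{\rm loc}(\Omega)$ such that
\begin{align}\label{eq:C}
C_k:=G_k+P_kI\quad\text{satisfies}\quad\di C_k=\di V_k\quad\text{in }\Omega.
\end{align}
Fix $\chi_0\in C_c^\infty(\Omega)$ with integral one and normalise $\int P_k\chi_0\dif x=0$. Since $\Omega$ is connected, every test function is the sum of a multiple of $\chi_0$ and the divergence of a test field. Hence $(P_k)$ converges in $\mathscr D'(\Omega)$, and so $C_k\to\mathbf C$ for some distribution $\mathbf C$. From \eqref{eq:C} we obtain in $\Omega$
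\begin{align}\label{eq:elliptic}
\Delta P_k=-\di\di G_k,\qquad\Delta^2\mathcal YH_k=\nabla\big(\Delta\di G_k-\nabla\di\di G_k\big).
\end{align}
By Lemma~\ref{lem:measure}, a subsequence of $(P_k)$ converges a.e.\ to a function $P$. Applying the lemma to $C_k$ too, we have
\begin{align}\label{eq:Cae}
C_k\to C:=u\otimes u+\big(P-\tfrac1n|u|^2\big)I\ \text{ a.e.},\qquad|C_k|\leq c_K(1+\Lambda_k)\ \text{ a.e.\ on }K.
\end{align}

\begin{lemma}[Convergence on level sets]\label{lem:level}
Let $h\colon\R^n\to\R$ be Lipschitz, let $K\subset\Omega$ be compact, and put $K_t:=K\cap\{h=t\}$. Then $C\in L^1(K_t;\Haus)$ for a.e.\ $t$, and the functions $t\mapsto\int_{K_t}|C_k-C|\dif\Haus$ tend to zero in measure.
\end{lemma}
\begin{proof}
Let $I_k(t):=\int_{K_t}|C_k|^b\dif\Haus$. Lemma~\ref{lem:max}, \eqref{eq:Cae} and the coarea formula give
\[
|h(\mathcal O_{\lambda,k})|\leq\frac c\lambda,\qquad\int_{\R\setminus h(\mathcal O_{\lambda,k})}I_k\dif t\leq c\int_{K\setminus\mathcal O_{\lambda,k}}|C_k|^b\dif x\leq c(\lambda).
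\]
Thus $\sup_k|\{I_k>L\}|\to0$ as $L\to\infty$. By the coarea formula again, for a.e.\ $t$ the set $K_t$ has finite measure and $C_k\to C$ holds $\Haus$-a.e.\ on it. Fatou's lemma shows that $I(t):=\int_{K_t}|C|^b\dif\Haus\leq\liminf_kI_k(t)$. Therefore $|\{I>L\}|\leq\sup_k|\{I_k>L\}|$, and $I$ is finite a.e. For every $R>0$,
\[
\int_{K_t}|C_k-C|\dif\Haus\leq\int_{K_t}\min\{|C_k-C|,R\}\dif\Haus+c\,R^{1-b}\big(I_k(t)+I(t)\big).
\]
The first term tends to zero in $L^1(\R)$ by the coarea formula and dominated convergence. The second is small in measure for large $R$, uniformly in $k$.
\end{proof}

\begin{proposition}[Compactness]\label{prop:compact}
Assume \eqref{eq:seq} with each $u_k$ bounded, and let $\pi:=P+\mathcal QH-\frac1n|u|^2$. Then the following hold:
\begin{enumerate}
\item\label{it:c1} $u\otimes u+\pi I$ is slicewise integrable and $\di[u\otimes u+\pi I]=\di H$.
\item\label{it:c2} For $h$ and $\nu$ as in Theorem~\ref{thm:main}\ref{it:cv} and a.e.\ $t>0$, the field $(u\otimes u+\pi I-H)\nu$ is integrable over $\{h=t\}$ with integral zero.
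\item\label{it:c3} Along the chosen subsequence, $\mathcal YH_k\to\mathcal YH$ in $L^1_{\rm loc}(\Omega)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Note that $u\otimes u+\pi I-H=C-V$.

Ad \ref{it:c1}. Since $\di\mathbf C=\di V$, it suffices to show that $C$ is slicewise integrable with $[C]=\mathbf C$. We first claim that for compact $K\subset\Omega$
\begin{align}\label{eq:Cbound}
\sup_k\Big|\int C_k\zeta\dif x\Big|\leq c_K|\zeta|_\gamma\qquad\text{if }\supp\zeta\subset K.
\end{align}
For $G_k$ this is Lemma~\ref{lem:G}\ref{it:G1}. For $P_k$, choose $\eta\in C_c^\infty(\Omega)$ equal to one near $K$ and let $f:=\eta\,(\Gamma*\zeta)$. The Schauder estimates give $|\nabla^2f|_\gamma\leq c|\zeta|_\gamma$. Moreover $\Delta f=\zeta+\tilde\zeta$, where $\tilde\zeta$ stays in a bounded subset of $C_c^\infty(\Omega)$ for $|\zeta|_\gamma\leq1$. By \eqref{eq:elliptic},
\[
\int P_k\zeta\dif x=-\int G_k:\nabla^2f\dif x-\int P_k\tilde\zeta\dif x.
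\]
The first term is bounded by Lemma~\ref{lem:G}\ref{it:G1}, and the second because $(P_k)$ converges in $\mathscr D'(\Omega)$. This proves \eqref{eq:Cbound}.

Now fix a unit vector $\xi$ and $\chi\in C_c^\infty(\Omega)$. Let $\Phi_k(t):=\int_{\Sigma_{\xi,t}}\chi C_k\xi\dif\Haus$, and define $\Phi$ in the same way with $C$. These functions vanish outside a fixed interval, and $\Phi_k\to\Phi$ in measure by Lemma~\ref{lem:level}. Given $A\subset\R$ with $|A|\leq1$, let
\[
w(t):=\int_{-\infty}^t\one_{A\cap\{\Phi_k\neq0\}}\frac{\Phi_k}{|\Phi_k|}\dif\tau.
\]
Then $|w|\leq|A|$ and $|w'|\leq1$, so $|w|_\gamma\leq|A|^{1-\gamma}$. We test \eqref{eq:C} with $\varphi(x):=\chi(x)w(x\cdot\xi)$ and use \eqref{eq:Cbound}:
\[
\int_A|\Phi_k|\dif t=\int V_k:\nabla\varphi\dif x-\int C_k:\big(w(x\cdot\xi)\otimes\nabla\chi\big)\dif x\leq c|A|^{\frac1{s'}}+c|A|^{1-\gamma}.
\]
Hence $(\Phi_k)$ is equi-integrable, and $\Phi_k\to\Phi$ in $L^1(\R)$ by Vitali's theorem. Consequently
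\[
\int_\R\Phi\dif t=\lim_k\int\chi C_k\xi\dif x=\langle\mathbf C,\chi\rangle\xi.
\]

Ad \ref{it:c2}. Write $\Psi_W(t):=\int_{\{h=t\}}W\nu\dif\Haus$ for $t>0$. If $W\in L^1_{\rm loc}(\Omega)$ and $\zeta$ is a bounded Borel function, the coarea formula gives
\begin{align}\label{eq:coarea}
\int_0^\infty\zeta\Psi_W\dif t=-\int_{\{h>0\}}\zeta(h)W\nabla h\dif x.
\end{align}
For $\zeta\in C_c^\infty(0,\infty)$, the field $\zeta(h)\nabla h$ is the gradient of a Lipschitz function with compact support in $\Omega$. So \eqref{eq:C} implies $\Psi_{C_k}=\Psi_{V_k}$ a.e. The right-hand side converges weakly in $L^1$ to $\Psi_V$ by \eqref{eq:coarea}. The left-hand side converges in measure to $\Psi_C$ by Lemma~\ref{lem:level}. Weakly convergent sequences in $L^1$ are equi-integrable, and therefore $\Psi_C=\Psi_V$ a.e.

Ad \ref{it:c3}. We have $\mathcal YH_k\rightharpoonup\mathcal YH$ in $L^s$. By \eqref{eq:elliptic} and Lemma~\ref{lem:measure} the sequence is also locally Cauchy in measure. Since $s>1$, the claim follows.
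\end{proof}

\subsection{Sharpness of the exponent}\label{sec:sharp}

The exponent $p_0$ is the one at which a thin jet with fixed momentum flux has bounded dissipation. Write $x=(x_1,x')$, and fix $W\in C_c^\infty((0,1)^{n-1})$ such that $U:=\partial_2W$ satisfies $\int U^2\dif x'=1$.

\begin{remark}[Failure of compactness at $p_0$]
Let $0\in\Omega$, let $0\neq\zeta\in C_c^\infty(\R)$ be supported near $0$, and put
\[
u_k:=k^{\frac{n-1}2}\big(\zeta(x_1)U(kx')e_1-k^{-1}\zeta'(x_1)W(kx')e_2\big).
\]
These fields are solenoidal, bounded in $W^{1,p_0}$ and tend to zero in $L^1$. For $1<s<\frac n{n-1}$ we have $u_k\otimes u_k=\zeta^2k^{n-1}U^2(kx')\,e_1\otimes e_1+R_k$ with $R_k\to0$ in $L^s$. The divergence $f_k$ of the first term is bounded in $L^1$. So \eqref{eq:euler} holds with $H_k:=R_k+\nabla(\Gamma*f_k)$, which is bounded in $L^s(\Omega)$. The divergence of a weak limit $H$ is the measure $(\zeta^2)'e_1\dif x_1$ on the $x_1$-axis. This is not a gradient, so the limit $u=0$ does not solve the limit equation.
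\end{remark}

Below $p_0$ such jets cost nothing, and the standard convex integration scheme with concentrated Mikado flows applies, cf.\ \cite{DS,Luo,BMS}. We include the short argument.

\begin{proposition}\label{prop:dense}
Let $1<p<p_0$, $\alpha=0$ and $F\in L^{p'}(\Omega)$. Then the weak solutions of \eqref{eq:system} are dense in $W^{1,p}_{0,\di}(\Omega)$.
\end{proposition}
\begin{proof}
By Korn's inequality and the Hahn--Banach theorem we may take $F$ symmetric. Call a symmetric $R\in L^1(\Omega)$ a \emph{defect} of $u\in C^\infty_{c,\di}(\Omega)$ if \eqref{eq:weak} holds with $u\otimes u+R$ in place of $u\otimes u$. Every such $u$ has a defect, and we may add to it integrable multiples of $I$.

Let $\chi\in C_c^\infty(\Omega)$. Let $W_\ell$ be the $1$-periodic extension of $\ell^{(n-3)/2}W(\ell x')$, and $U_\ell:=\partial_2W_\ell$. Then $U_\ell^2$ has mean one. As $\ell\to\infty$ we have $W_\ell\to0$ in $L^2\cap W^{2,p}$ of the unit cell, because $p<p_0$. The periodic solution $D_\ell$ of $\Delta D_\ell=U_\ell^2-1$ with mean zero is bounded in $W^{1,1}$ of the cell. With $d_j:=e_1\partial_j-e_j\partial_1$ define
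\[
w_k:=d_2\big(k^{-1}\chi W_\ell(kx')\big),\qquad A_k:=\sum_{j\geq2}(d_j\otimes d_j)\big(k^{-2}\chi^2D_\ell(kx')\big).
\]
Both are divergence-free, and $\int A_k\dif x=0$. Choose $\ell=\ell(k)$ so large that $w_k\to0$ in $W^{1,p}$. Since $w_k-\chi U_\ell(kx')e_1\to0$ in $L^2$, we get
\[
w_k\otimes w_k-\chi^2e_1\otimes e_1-A_k\to0\ \text{ in }L^1,\qquad\|w_k\|_2\to\|\chi\|_2.
\]
Thus, if $R$ is a defect of $u$, then $u+w_k$ has defects which converge in $L^1$ to $R-\chi^2e_1\otimes e_1$. By rotation, $e_1$ may be replaced by any unit vector.

Let $\tau>0$. Approximate $R$ in $L^1$ by a finite sum of constant matrices times squares of test functions with disjoint supports. Add multiples of $I$ to make these matrices positive semidefinite, and diagonalise. This gives a defect within $L^1$-distance $\tau$ of a finite sum $\sum_i\chi_i^2\nu_i\otimes\nu_i$, where $|\nu_i|=1$ and $\sum_i\|\chi_i\|_2^2\leq c(\|R\|_1+\tau)$. We remove the summands one at a time. Each new perturbation is almost orthogonal in $L^2$ to the previous ones, as $w_k\to0$ in $L^1$. We arrive at $u'\in C^\infty_{c,\di}(\Omega)$ with a defect $R'$ such that
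\[
\|R'\|_1\leq2\tau,\qquad\|u'-u\|_{W^{1,p}}\leq\tau,\qquad\|u'-u\|_2^2\leq c(\|R\|_1+\tau).
\]
Iterating with $4^{-j}\tau$ in place of $\tau$ produces a sequence which converges in $L^2\cap W^{1,p}$. Its limit is a weak solution within $W^{1,p}$-distance $2\tau$ of $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\emph{Approximation.} Fix $q>\max\{n,p'\}$ and let $s:=q'\in(1,p)$. For $k\in\mathbb N$ there is $u_k\in W^{1,q}_{0,\di}(\Omega)$ such that
\begin{align}\label{eq:approx}
\int_\Omega(S_k+R_k-u_k\otimes u_k-F):\nabla\varphi+\alpha(u_k-v)\cdot\varphi\dif x=0
\end{align}
for all $\varphi\in W^{1,q}_{0,\di}(\Omega)$, where $S_k:=S(\E u_k)$ and $R_k:=\frac1k|\E u_k|^{q-2}\E u_k$. Indeed, the convective term is completely continuous since $q>n$, and it vanishes for $\varphi=u_k$. The remaining terms define a bounded, continuous, monotone and coercive operator. So the surjectivity theorem for pseudomonotone operators \cite[Chapter~2]{Lio} applies. Each $u_k$ is bounded. Testing with $u_k$ and using Korn's inequality, we find
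\[
\alpha\|u_k\|_2^2+\|\nabla u_k\|_p^p+\tfrac1k\|\E u_k\|_q^q\leq c.
\]
Hence $R_k\to0$ in $L^s$. Along a subsequence, $u_k\rightharpoonup u$ in $W^{1,p}_{0,\di}(\Omega)$ and $S_k\rightharpoonup\bar S$ in $L^{p'}(\Omega)$. If $\alpha>0$, then also $u_k\rightharpoonup u$ in $L^2(\Omega)$.

The fields $J_k:=\alpha\nabla(\Gamma*(u_k-v))$ converge strongly in $L^p(\Omega)$ to a field $J$ with $\di J=\alpha(u-v)$. By \eqref{eq:approx}, assumption \eqref{eq:seq} holds with
\[
H_k:=S_k+R_k-F-J_k,\qquad H:=\bar S-F-J\qquad\text{on }\Omega.
\]
Let $\pi$ be given by Proposition~\ref{prop:compact}.

\emph{Identification of the stress.} Since $R_k-J_k$ converges strongly in $L^s(\Omega)$, Proposition~\ref{prop:compact}\ref{it:c3} shows that $\mathcal Y(S_k-\bar S)\to0$ in $L^1_{\rm loc}(\Omega)$. Moreover, $\mathcal Y(S_k-\bar S)$ and $\mathcal Q(S_k-\bar S)$ are bounded in $L^{p'}$.

Let $D\Subset\Omega$ be a ball and $0\leq\eta\in C_c^\infty(D)$. Take $z_k$ from Lemma~\ref{lem:FMP} for $w_k:=u_k-u$. By \eqref{eq:helm},
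\[
\int(S_k-\bar S):\nabla(\eta z_k)\dif x=\int\mathcal Y(S_k-\bar S):\nabla(\eta z_k)\dif x+\int\mathcal Q(S_k-\bar S)\di(\eta z_k)\dif x.
\]
Both integrands on the right are equi-integrable by H\"older's inequality. Both tend to zero in measure; for the second we use that $\di z_k=0$ outside sets of vanishing measure. Since $z_k\to0$ in $L^p$ and $\nabla z_k\rightharpoonup0$, we conclude that
\[
\int\eta\,S_k:\E z_k\dif x\to0.
\]
For every symmetric $A\in L^p(D)$ it follows that
\[
\int\eta\,(\bar S-S(A)):(\E u-A)\dif x=\lim_k\int\eta\,(S_k-S(A)):(\E z_k+\E u-A)\dif x.
\]
The integrands on the right are equi-integrable. By \eqref{eq:S} they are non-negative where $\E z_k=\E u_k-\E u$. Hence the left-hand side is non-negative. Take $A=\E u-\tau A'$ with arbitrary symmetric $A'\in L^p(D)$, divide by $\tau$ and let $\tau\downarrow0$. This gives $\eta\bar S=\eta S(\E u)$. As $D$ and $\eta$ were arbitrary, $\bar S=S(\E u)$ a.e.\ in $\Omega$.

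\emph{Conclusion.} Property \ref{it:eq} is now Proposition~\ref{prop:compact}\ref{it:c1}. Property \ref{it:cv} follows from Proposition~\ref{prop:compact}\ref{it:c2}, because \eqref{eq:coarea} yields $\Psi_J(t)=\alpha\int_{\{h>t\}}(u-v)\dif x$ for a.e.\ $t>0$. By monotonicity,
\[
\int S_k:\E u_k\dif x\geq\int S_k:\E u+S(\E u):(\E u_k-\E u)\dif x\to\int S(\E u):\E u\dif x.
\]
So \ref{it:en} follows from \eqref{eq:approx} with $\varphi=u_k$, using the weak lower semicontinuity of the $L^2$-norm if $\alpha>0$. The first claim of \ref{it:weak} follows from \ref{it:eq} and Lemma~\ref{lem:slice}\ref{it:fub} with $M=\nabla\varphi$. Finally, $u\in L^2(\Omega)$ holds by the a priori bound if $\alpha>0$, and by Sobolev's embedding if $p\geq\frac{2n}{n+2}$. \qed

\begin{thebibliography}{99}
\bibitem{AbFe} A.~Abbatiello, E.~Feireisl, \emph{On a class of generalized solutions to equations describing incompressible viscous fluids}, Ann. Mat. Pura Appl. 199 (2020), 1183--1195.
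\bibitem{AF} E.~Acerbi, N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Ration. Mech. Anal. 86 (1984), 125--145.
\bibitem{Alb} G.~Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. 100 (1991), 110--118.
\bibitem{All} W.~K.~Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.
\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch, F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.
\bibitem{BDF} D.~Breit, L.~Diening, M.~Fuchs, \emph{Solenoidal Lipschitz truncation and applications in fluid mechanics}, J. Differential Equations 253 (2012), 1910--1942.
\bibitem{BDG} D.~Breit, L.~Diening, F.~Gmeineder, \emph{The Lipschitz truncation of functions of bounded variation}, arXiv:1908.10655.
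\bibitem{BMS} J.~Burczak, S.~Modena, L.~Sz\'ekelyhidi, \emph{Non uniqueness of power-law flows}, Comm. Math. Phys. 388 (2021), 199--243.
\bibitem{DS} S.~Daneri, L.~Sz\'ekelyhidi, \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017), 471--514.
\bibitem{DMS} L.~Diening, J.~M\'alek, M.~Steinhauer, \emph{On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications}, ESAIM Control Optim. Calc. Var. 14 (2008), 211--232.
\bibitem{DRW} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka, J.~Wolf, \emph{Existence of weak solutions for unsteady motions of generalized Newtonian fluids}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 1--46.
\bibitem{DM} R.~J.~DiPerna, A.~Majda, \emph{Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow}, J. Amer. Math. Soc. 1 (1988), 59--95.
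\bibitem{FMP} I.~Fonseca, S.~M\"uller, P.~Pedregal, \emph{Analysis of concentration and oscillation effects generated by gradients}, SIAM J. Math. Anal. 29 (1998), 736--756.
\bibitem{FMS97} J.~Frehse, J.~M\'alek, M.~Steinhauer, \emph{An existence result for fluids with shear dependent viscosity -- steady flows}, Nonlinear Anal. 30 (1997), 3041--3049.
\bibitem{FMS03} J.~Frehse, J.~M\'alek, M.~Steinhauer, \emph{On analysis of steady flows of fluids with shear-dependent viscosity based on the Lipschitz truncation method}, SIAM J. Math. Anal. 34 (2003), 1064--1083.
\bibitem{Gav} A.~V.~Gavrilov, \emph{A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.
\bibitem{Lad} O.~A.~Ladyzhenskaya, \emph{The mathematical theory of viscous incompressible flow}, 2nd ed., Gordon and Breach, 1969.
\bibitem{Lio} J.-L.~Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
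\bibitem{Luo} X.~Luo, \emph{Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes equations in high dimensions}, Arch. Ration. Mech. Anal. 233 (2019), 701--747.
\bibitem{Ruz} M.~R\r{u}\v{z}i\v{c}ka, \emph{A note on steady flow of fluids with shear dependent viscosity}, Nonlinear Anal. 30 (1997), 3029--3039.
\bibitem{Zhe} Y.~Zheng, \emph{Concentration-cancellation for the velocity fields in two dimensional incompressible fluid flows}, Comm. Math. Phys. 135 (1991), 581--594.
\end{thebibliography}

\end{document}
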